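\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SA}{\mathsf{SA}(2,\mathbb{Z})}
\newcommand{\GA}{\mathsf{GA}(2,\mathbb{Z})}
\newcommand{\Halt}{\mathsf{Halt}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bd}{\boldsymbol{d}}
\newcommand{\be}{\boldsymbol{e}}
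\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\byy}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bzer}{\boldsymbol{0}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\trk}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{The Identity Problem in $\SL(3,\Z)$ is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{matrix semigroup, special linear group, special affine group, Identity Problem, Group Problem, undecidability}

\begin{abstract}
We prove that no algorithm decides whether a finitely generated sub-semigroup of $\SL(3,\Z)$ contains the identity matrix (the \emph{Identity Problem}), or whether it is a group (the \emph{Group Problem}).
The same holds in every finite index subgroup of $\SL(3,\Z)$.
Dong (2023) had shown that the two problems are \textbf{NP}-complete in the subgroup $\SA=\Z^2\rtimes\SL(2,\Z)$.
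We extend that theorem to a classification of all groups between $\SA$ and $\SL(3,\Z)$: the problems are \textbf{NP}-complete in those of infinite index, and undecidable in all others.
We also construct a finitely generated sub-semigroup of $\SA$ with undecidable membership.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Decision problems for matrix semigroups}
Let $\Gamma$ be a group of integer matrices.
For a finite set $\mG\subseteq\Gamma$, write $\gen{\mG}$ for the set of non-empty products of elements of $\mG$, and $\gen{\mG}_{grp}$ for the subgroup they generate.
The following questions take as input $\mG$ and, for the first two, a matrix $M\in\Gamma$. Entries are written in binary.
\begin{enumerate}[label=\roman*.]
\item \textit{(Semigroup Membership)} Is $M\in\gen{\mG}$?
\item \textit{(Group Membership)} Is $M\in\gen{\mG}_{grp}$?
\item \textit{(Identity Problem)} Is the identity matrix $I$ in $\gen{\mG}$?
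\item \textit{(Group Problem)} Is $\gen{\mG}$ a group?
\end{enumerate}
The first two go back to Markov~\cite{Mar47} and Mikhailova~\cite{Mik66}, and the last two to Choffrut and Karhum\"aki~\cite{CK05}.

All four are decidable in $\SL(2,\Z)$ \cite{CK05,BHP17,Loh21,BHP24} and undecidable in $\SL(4,\Z)$ \cite{Mik66,BP10}.
The undecidability proofs store two independent words in two diagonal blocks.
Ko, Niskanen and Potapov~\cite{KNP18} showed that the monoid $\{0,1\}^*\times\{0,1\}^*$ does not embed in $\SL(3,\Z)$, and took this as evidence for decidability in dimension three.
Earlier undecidability results in low dimension use matrices that are not invertible over $\Z$.
Examples are mortality, treated by Paterson~\cite{Pat70} in dimension three and by the recent preprint~\cite{QSDL26} in dimension two, and an identity problem with integrality tests for rational $3\times3$ matrices, due to Halava and Niskanen~\cite{HN24}.

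Progress inside $\SL(3,\Z)$ has been on the decidable side.
The Identity Problem is decidable in the Heisenberg group~\cite{KNP18} and, by work of Bodart and Dong~\cite{BD24}, in every virtually solvable matrix group over the algebraic numbers.
The result closest to this paper is the theorem of Dong~\cite{Don25} that the Identity Problem and the Group Problem are \textbf{NP}-complete in the special affine group $\SA$.
That paper left open all four problems in $\SL(3,\Z)$, as well as Semigroup Membership in $\SA$.
We settle all of these except Group Membership; see Table~\ref{tbl:art}.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
 & Semigroup Membership & Group Membership & Identity \& Group Problem\\
\hline\hline
$\SL(2,\Z)$ & NP-complete~\cite{BHP24} & PTIME~\cite{Loh21} & NP-complete~\cite{BHP17}\\ \hline
$\SA$ & Undecidable$^*$ & Decidable~\cite{Del17} & NP-complete~\cite{Don25}\\ \hline
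$\SL(3,\Z)$ & Undecidable$^*$ & ? & Undecidable$^*$\\ \hline
$\SL(4,\Z)$ & Undecidable~\cite{Mik66} & Undecidable~\cite{Mik66} & Undecidable~\cite{BP10}\\ \hline
\end{tabular}
\medskip
\caption{Entries marked $*$ are proved in this paper.}\label{tbl:art}
\end{table}

\subsection*{From $\SA$ to $\SL(3,\Z)$}
For $A\in\GL(2,\Z)$ and $\ba\in\Z^2$, put
\[
(A,\ba)\coloneqq\begin{pmatrix}A&\ba\\0&1\end{pmatrix},
\qquad\text{so that}\qquad (A,\ba)(B,\bb)=(AB,\ba+A\bb).
\]
We call $A$ the \emph{linear part} and $\ba$ the \emph{translation part}.
These matrices form the affine group $\GA$, and those with $\det A=1$ form $\SA\le\SL(3,\Z)$.

Our main result is that the Identity Problem and the Group Problem are undecidable in $\SL(3,\Z)$ and in each of its finite index subgroups (Theorem~\ref{thm:main}).
For the Identity Problem, all generators but one can be fixed in advance.
We also carry Dong's \textbf{NP} upper bound over to $\GA$, and so determine the status of both problems in every group between $\SA$ and $\SL(3,\Z)$ (Theorem~\ref{thm:dichotomy}).
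Finally, we show that Semigroup Membership is undecidable already in $\SA$ (Theorem~\ref{thm:membership}).

The undecidability proof has two steps.
The first takes place in $\SA$.
We identify $\Z^2$ with $\Z[\sqrt2]$, and store a word as the digits of a number in base $\lambda$, where $\lambda$ is a large unit of norm one.
Galois conjugation $z\mapsto\bar z$ exchanges $\lambda$ and $\lambda^{-1}$, so it reverses the word.
The map $z\mapsto(2+\sqrt2)z+\bar z$ lies in $\SL(2,\Z)$, and it writes a word and its mirror image at the same time.
Two reflections about different centres compose to a shift.
An automaton over $\SA$ can therefore compare a word with an arbitrarily distant shift of itself, which is enough to verify a computation of a Turing machine.

The second step closes this automaton into a cycle and encodes its states by matrices.
The danger is that errors made in different rounds of the cycle cancel each other.
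By Dong's theorem, no encoding within $\SA$ can succeed.
However, the matrices computed by our automaton have base-$\lambda$ expansions with digits in a finite set that does not depend on $\lambda$.
This lets us find transvections in $\SL(3,\Z)$ that are in general position with respect to all of these infinitely many matrices at once.
A ping-pong argument then shows that errors never cancel.

Several ingredients come from earlier work.
Checking a computation by two reversals is classical in language theory; see Baker and Book~\cite{BB74}.
Cadilhac, Chistikov and Zetzsche~\cite{CCZ20} used digit expansions to study automata over Baumslag--Solitar groups, and base $\lambda$ was proposed in~\cite[Section~6]{Don25} as a route to decidability.
Encoding states by free group elements is a standard device~\cite{BP10,LS10}.
Projective ping-pong is due to Tits~\cite{Tit72}; for a version with transvections in $\SL(n,\Z)$, see Gelander and Meiri~\cite{GM16}.

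\section{Preliminaries}

\subsection*{Words, automata and Turing machines}
An \emph{automaton} over a group is a finite directed multigraph whose edges are labelled by group elements, together with an initial vertex $\iota$ and a final vertex $\tau$.
Vertices are called \emph{states}, and edges are called \emph{transitions}.
For a path $\pi$, let $\ev(\pi)$ be the product of its labels from left to right; an empty path gives $I$.
A path is \emph{accepting} if it goes from $\iota$ to $\tau$.

Fix a Turing machine with a one-way infinite tape and undecidable halting problem.
Write its configurations as words over the alphabet $\Delta$ of tape symbols and machine states.
Let $\square\in\Delta$ be the blank and $h\in\Delta$ the halting state.
On a tape of fixed length, the moves are described by finitely many rules $(\ell,\ell')$ with $\ell,\ell'\in\Delta^+$ and $|\ell|=|\ell'|$.
Write $d\to c$ if $c$ is obtained from $d$ by replacing one factor $\ell$ with $\ell'$ according to a rule.
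Then the set
\[
\Halt\coloneqq\{x\in\Delta^+\mid x\square^p\to^* d\text{ for some $p\ge0$ and some word $d$ containing }h\}
\]
is undecidable.

\begin{lem}[{\cite{CK05,BP10}}]\label{lem:subset}
Let $\mG$ be a finite subset of a group.
Then $I\in\gen{\mG}$ if and only if some non-empty subset of $\mG$ generates a semigroup that is a group.
\end{lem}

\subsection*{Linear algebra}
We write $\|\cdot\|$ for the Euclidean norm of vectors and the operator norm of matrices.
Let $\lambda>1$, and let $C_j$, $j\le d$, be real numbers or matrices of norm at most $\rho$, almost all zero.
Summing a geometric series gives
\begin{equation}\label{eq:lead}
\sum_{j\le d}\lambda^jC_j=\lambda^d(C_d+R)\qquad\text{with}\quad\|R\|\le\frac{\rho}{\lambda-1}.
\end{equation}
If $\bv\in\Z^3$ is a column vector and $\varphi$ is an integer row vector with $\varphi\bv=0$, then the \emph{transvection} $I+\bv\varphi$ lies in $\SL(3,\Z)$.
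Its $n$-th power is $I+n\bv\varphi$ for every $n\in\Z$.
The standard basis of $\Z^3$ is denoted by $\be_1,\be_2,\be_3$.

\subsection*{Group theory}
\begin{lem}\label{lem:schottky}
Let $U_0,\dots,U_k\in\SL(2,\R)$ have trace greater than $2$, and suppose that their $2k+2$ eigenlines are distinct.
Then for all large $r$, the matrices $U_0^r,\dots,U_k^r$ freely generate a free group.
\end{lem}
\begin{proof}
In the projective line, choose pairwise disjoint open sets $W_i$ such that $W_i$ contains both eigenlines of $U_i$.
If $|n|$ is large, $U_i^n$ maps the complement of $W_i$ into $W_i$.
The ping-pong lemma~\cite[Section~II.B]{dlH00} applies.
\end{proof}

The next three results are needed only for the classification in Theorem~\ref{thm:dichotomy}.

\begin{thm}[Dong~\cite{Don25}]\label{thm:dong}
In $\SA$, both the Identity Problem and the Group Problem are NP-complete.
\end{thm}

\begin{thm}[Bell, Hirvensalo, Potapov~\cite{BHP24}]\label{thm:bhp}
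Semigroup Membership in $\GL(2,\Z)$ is in NP.
\end{thm}

\begin{thm}[Tits~\cite{Tit76}]\label{thm:tits}
For every integer $c\ne0$, the six matrices $I+c\,\be_i\be_j^\top$, $i\ne j$, generate a finite index subgroup of $\SL(3,\Z)$.
\end{thm}

\section{Overview of the proof}\label{sec:overview}

We derive the main theorems from three propositions, which are proved in Sections~\ref{sec:sim}, \ref{sec:finite} and~\ref{sec:infinite}.
The first provides an automaton over $\SA$ that simulates the Turing machine.
The order of its quantifiers matters: the graph and the set $\mF$ are chosen before the base $\lambda$.

\begin{prop}\label{prop:automaton}
Let $\kappa\ge1$ be an integer.
There exist a finite directed multigraph with distinguished vertices $\iota,\tau$, and a finite set $\mF$ of real $3\times3$ matrices, with the following property.
Let $r$ be any sufficiently large multiple of $\kappa$, and put $\lambda\coloneqq(3+2\sqrt2)^r$.
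Then one can label the graph to obtain an automaton $\mA$ over $\SA$, and choose elements $E_x\in\SA$ computable from $x\in\Delta^+$, so that:
\begin{enumerate}[label=(\roman*)]
\item $x\in\Halt$ if and only if $E_x\ev(\pi)=I$ for some accepting path $\pi$.
\item For every non-empty closed path $\pi$, the linear part of $\ev(\pi)$ is not $I$.
\item Let $\mE$ be the set of all matrices $\ev(\pi)$ and $E_x\ev(\pi)$, where $\pi$ is any path, possibly empty, and $x\in\Delta^+$.
Each element of $\mE$ is a finite sum $\sum_{j\in\Z}\lambda^jC_j$ with $C_j\in\mF$, where the bottom right entry of $C_j$ is $1$ for $j=0$ and $0$ for $j\neq0$.
\item All labels and all $E_x$ are products of $\kappa$-th powers of elements of $\SA$.
\end{enumerate}
\end{prop}

The second proposition turns this automaton into an instance of the Identity Problem.

\begin{prop}\label{prop:finite}
Let $\Gamma$ be a finite index subgroup of $\SL(3,\Z)$.
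There exist a finite set $\mG\subseteq\Gamma$ and matrices $M_x\in\Gamma$, computable from $x\in\Delta^+$, such that $I\in\gen{\mG\cup\{M_x\}}$ if and only if $x\in\Halt$.
\end{prop}

The third covers the remaining groups that contain $\SA$.

\begin{prop}\label{prop:infinite}
Let $\Gamma$ be an infinite index subgroup of $\SL(3,\Z)$ containing $\SA$.
Then the Group Problem in $\Gamma$ is in NP.
\end{prop}

\begin{thm}\label{thm:main}
Let $\Gamma$ be $\SL(3,\Z)$ or any of its finite index subgroups.
The Identity Problem, the Group Problem and Semigroup Membership are undecidable in $\Gamma$.
Moreover, there is a fixed finite set $\mG\subseteq\Gamma$ for which it is undecidable, given $M\in\Gamma$, whether $I\in\gen{\mG\cup\{M\}}$.
\end{thm}
\begin{proof}
The last assertion follows from Proposition~\ref{prop:finite}, because $\Halt$ is undecidable.
So the Identity Problem is undecidable, and it is a special case of Semigroup Membership.
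By Lemma~\ref{lem:subset}, an algorithm for the Group Problem, applied to every non-empty subset of the input, would decide the Identity Problem.
\end{proof}

\begin{thm}\label{thm:dichotomy}
Let $\SA\le\Gamma\le\SL(3,\Z)$.
The Identity Problem and the Group Problem in $\Gamma$ are NP-complete if $\Gamma$ has infinite index in $\SL(3,\Z)$, and undecidable otherwise.
\end{thm}
\begin{proof}
Theorem~\ref{thm:main} covers finite index.
For infinite index, the Group Problem is in NP by Proposition~\ref{prop:infinite}.
So is the Identity Problem, by guessing the subset in Lemma~\ref{lem:subset}.
Both are NP-hard by Theorem~\ref{thm:dong}.
\end{proof}

\section{Simulating a Turing machine}\label{sec:sim}

This section proves Proposition~\ref{prop:automaton}.

\subsection{Computations as shifts}
Let $\#$ be a new letter, and identify $\Delta\cup\{\#\}$ with $\{1,\dots,D\}$.
We use words with two tracks, whose letters are pairs $\trk ab$ with $0\le a,b\le D$.
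With such a word $w=\trk{a_0\cdots a_{n-1}}{b_0\cdots b_{n-1}}$ we associate the polynomials
\[
f_w\coloneqq\sum_t a_tX^t,\qquad g_w\coloneqq\sum_t b_tX^t.
\]
Let $\mL$ be the set of words
\begin{equation}\label{eq:L}
\trk{\square^p\#}{0^{p+1}}\ \trk{c_1\#}{d_0\#}\cdots\trk{c_k\#}{d_{k-1}\#}\ \trk{0^{|d_k|+1}}{d_k\#},
\end{equation}
where $p,k\ge0$, the $c_i$ and $d_i$ are words over $\Delta$, $d_{i-1}\to c_i$ for $1\le i\le k$, and $d_k$ contains $h$.
This language is regular.
Indeed, the words $\trk cd$ with $d\to c$ form the union, over all rules, of the languages $\Theta^*\trk{\ell'}{\ell}\Theta^*$, where $\Theta=\{\trk aa\mid a\in\Delta\}$.
For $x\in\Delta^+$, put $\widehat x\coloneqq\trk{x}{0^{|x|}}$.

\begin{lem}\label{lem:shift}
We have $x\in\Halt$ if and only if $g_w=X^{2m}f_w$ for some $w\in\widehat x\mL$ and some integer $m$ with $0\le m\le|w|$.
\end{lem}
\begin{proof}
Let $w$ be $\widehat x$ followed by the word~\eqref{eq:L}, and put $c_0\coloneqq x\square^p$.
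The upper track of $w$ is $c_0\#\cdots c_k\#$ followed by zeros.
The lower track consists of $|c_0|+1$ zeros followed by $d_0\#\cdots d_k\#$.

If $g_w=X^{2m}f_w$, the two tracks agree once zeros are erased.
Then $c_i=d_i$ for all $i$, so $c_0\to\dots\to c_k$ and $x\in\Halt$.

Conversely, let $x\square^p=c_0\to\dots\to c_k$, where $c_k$ contains $h$.
After appending a blank to every $c_i$ if necessary, $|c_0|+1$ is an even number $2m$.
Taking $d_i\coloneqq c_i$ gives the required word.
\end{proof}

\subsection{The automaton}
Identify $\Z^2$ with $\Z[\sqrt2]$ through the basis $(1,\sqrt2)$, and let $z\mapsto\bar z$ be the ring automorphism sending $\sqrt2$ to $-\sqrt2$.
Put
\[
\mu\coloneqq3+2\sqrt2,\qquad\alpha\coloneqq2+\sqrt2,\qquad\text{so that}\quad\mu\bar\mu=1,\quad\alpha\bar\alpha=2.
\]
Fix a power $\gamma$ of $\mu$ with $\gamma>5D$.
Define $\Z$-linear maps of $\Z[\sqrt2]$ by
\[
U_0(z)\coloneqq\mu z,\qquad B_i(z)\coloneqq\alpha z+\gamma^{i-1}\bar z\quad(i\ge1).
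\]
In the coordinates $(z,\bar z)$ on $\Z[\sqrt2]\otimes\R$, their matrices are
\[
\begin{pmatrix}\mu&0\\0&\mu^{-1}\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}\alpha&\gamma^{i-1}\\\gamma^{1-i}&\bar\alpha\end{pmatrix}.
\]
Both have determinant one, so $U_0,B_i\in\SL(2,\Z)$.
Put $U_i\coloneqq B_iU_0B_i^{-1}$ for $i\ge1$, and
\[
A_i\coloneqq U_i^r\qquad(i\ge0).
\]
Thus $A_0$ is multiplication by $\lambda=\mu^r$ in the ring $\Z[\sqrt2]$.

\begin{lem}\label{lem:free}
For each $k$ and all large $r$, the matrices $A_0,\dots,A_k$ freely generate a free group.
\end{lem}
\begin{proof}
In the coordinates above, the eigenlines of $U_0$ are the axes.
For $i\ge1$, those of $U_i$ are spanned by the columns of $B_i$, whose ratios of first to second entry are $\alpha\gamma^{i-1}$ and $\alpha\gamma^{i-1}/2$.
Since $\gamma>2$, all these lines are distinct, and Lemma~\ref{lem:schottky} applies.
\end{proof}

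Take a finite word automaton $\mA_0$ for $\mL$, with initial state $\iota$ and without empty moves.
Give each transition reading $\trk ab$ the label
\begin{equation}\label{eq:label}
\big(A_0,\ \kappa(\gamma b-a)\big).
\end{equation}
Let $E_x$ be the product of the elements~\eqref{eq:label} over the letters of $\widehat x$.
To obtain $\mA$, add six states $s_1,\dots,s_6$ and put $\tau\coloneqq s_6$.
Add transitions labelled $I$ from each accepting state of $\mA_0$ to $s_1$, and from $s_i$ to $s_{i+1}$ for $i\le5$.
Finally add the following loops, where $a$ and $b$ range over $\{0,\dots,D\}$:
\[
\begin{array}{lll}
s_1:\ (A_0^{-1},0),\qquad & s_2:\ (A_2^{-1},-\kappa B_2(b)),\qquad & s_3:\ (A_2,0),\\[3pt]
s_4:\ (A_0^{-1},0), & s_5:\ (A_1^{-1},\kappa B_1(a)), & s_6:\ (A_1,0).
\end{array}
\]
Let $\mD\subseteq\kappa\Z^2$ be the finite set of translation parts of these loops and of all elements~\eqref{eq:label}.
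Neither the graph nor $\mD$ depends on $r$.
A \emph{run} is a possibly empty product
\begin{equation}\label{eq:run}
(A_i^\sigma,\bd_0)\cdots(A_i^\sigma,\bd_{n-1})=\Big(A_i^{\sigma n},\ \sum_{t=0}^{n-1}A_i^{\sigma t}\bd_t\Big)
\end{equation}
with $i\in\{0,1,2\}$, $\sigma=\pm1$ and $\bd_t\in\mD$.

\subsection{Proof of Proposition~\ref{prop:automaton}}
\emph{Property (i).}
Let $\pi$ be an accepting path.
It reads a word $w'\in\mL$ in $\mA_0$, and then takes $n_i\geq 0$ loops at $s_i$ for $i=1,\dots,6$.
Put $w\coloneqq\widehat xw'$.
Let $b_0,b_1,\dots$ be the digits chosen at $s_2$ and $a_0,a_1,\dots$ those chosen at $s_5$, and put $v\coloneqq\sum b_tX^t$ and $u\coloneqq\sum a_tX^t$.
By~\eqref{eq:run} and the identities $A_i^{-t}B_i=B_iA_0^{-t}$,
\begin{multline*}
E_x\ev(\pi)=\Big(A_0^{|w|-n_1},\ \kappa\big(\gamma g_w(\lambda)-f_w(\lambda)\big)\Big)
\cdot\Big(A_2^{n_3-n_2},\ -\kappa B_2\big(v(\lambda^{-1})\big)\Big)\\
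\cdot\big(A_0^{-n_4},\,0\big)\cdot\Big(A_1^{n_6-n_5},\ \kappa B_1\big(u(\lambda^{-1})\big)\Big).
\end{multline*}
For large $r$, the matrices $A_0,A_1,A_2$ are free generators by Lemma~\ref{lem:free}.
Taking exponent sums, we see that the linear part is $I$ exactly when
\begin{equation}\label{eq:balance}
n_2=n_3,\qquad n_5=n_6,\qquad |w|-n_1=n_4.
\end{equation}
Assume~\eqref{eq:balance} and put $m\coloneqq n_4$, so that $0\le m\le|w|$.
Since $\bar\lambda=\lambda^{-1}$,
\[
B_1\big(u(\lambda^{-1})\big)=\alpha u(\lambda^{-1})+u(\lambda),\qquad
B_2\big(v(\lambda^{-1})\big)=\alpha v(\lambda^{-1})+\gamma v(\lambda).
\]
The translation part of $E_x\ev(\pi)$ is therefore the element $\kappa F(\lambda)$ of $\Z[\sqrt2]\subseteq\R$, where
\begin{equation}\label{eq:F}
F\coloneqq\big(u-f_w\big)+\alpha\big(u(X^{-1})-X^mv(X^{-1})\big)+\gamma\big(g_w-X^mv\big).
\end{equation}

Every coefficient of the Laurent polynomial $F$ has the form $i+\alpha j+\gamma k$ with integers $|i|,|j|,|k|\le D$.
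These numbers form a finite set independent of $r$.
By~\eqref{eq:lead}, once $r$ exceeds a bound depending only on this set, $F(\lambda)=0$ implies $F=0$.
Moreover, $i+\alpha j+\gamma k=0$ forces $k=0$, because $|i+\alpha j|<5D<\gamma$.
It then forces $i=j=0$, because $\alpha$ is irrational.
Hence $F(\lambda)=0$ if and only if all three brackets in~\eqref{eq:F} vanish, that is,
\begin{equation}\label{eq:three}
u=f_w,\qquad v=X^mu,\qquad g_w=X^mv.
\end{equation}

If $E_x\ev(\pi)=I$, then~\eqref{eq:balance} and~\eqref{eq:three} hold.
So $g_w=X^{2m}f_w$, and $x\in\Halt$ by Lemma~\ref{lem:shift}.
Conversely, if $x\in\Halt$, take $w$ and $m$ from Lemma~\ref{lem:shift}.
Choose the loops at $s_2$ and $s_5$ so that $v=X^mf_w$ and $u=f_w$.
Choose the numbers of the other loops so that~\eqref{eq:balance} holds with $n_4=m$.
The resulting path satisfies $E_x\ev(\pi)=I$.

\smallskip
\emph{Property (ii).}
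A non-empty closed path stays inside $\mA_0$ or at a single state $s_i$.
Its linear part is a non-zero power of $A_0$, $A_1$ or $A_2$.

\smallskip
\emph{Property (iii).}
From now on we view $A_i$ as a real matrix and $\lambda$ as a real scalar.
Let $P_i^+$ and $P_i^-$ be the spectral projections of $U_i$ for the eigenvalues $\mu$ and $\mu^{-1}$.
They do not depend on $r$, and
\[
A_i^t=\lambda^tP_i^++\lambda^{-t}P_i^-\qquad(t\in\Z).
\]
By~\eqref{eq:run}, the linear part of a run is a sum of two terms $\lambda^jP_i^\pm$.
Its translation part is a sum of terms $\lambda^jP_i^\pm\bd$ with $\bd\in\mD$, in which each exponent $j$ occurs at most twice.

Every $E\in\mE$ is a product of eight runs $(L_1,\ba_1),\dots,(L_8,\ba_8)$: one for $E_x$, one for $\mA_0$, and one for each $s_i$.
Thus
\[
E=\Big(L_1\cdots L_8,\ \sum_{k=1}^8L_1\cdots L_{k-1}\ba_k\Big).
\]
Expand this expression, and let $\Pi$ stand for any product of at most eight of the matrices $P_0^\pm,P_1^\pm,P_2^\pm$.
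The linear part becomes a sum of $2^8$ terms $\lambda^j\Pi$.
The translation part becomes a sum of terms $\lambda^j\Pi\bd$, in which each exponent occurs at most $\sum_{k=1}^82^{k-1}\cdot2<2^9$ times.
Collect the terms with exponent $j$ into a matrix $C_j$, and put the bottom right entry $1$ into $C_0$.
The two upper blocks of $C_j$ are then sums of fewer than $2^9$ elements of finite sets that do not depend on $r$, $x$ or $\pi$.
So all $C_j$ lie in one finite set $\mF$, as required.

\smallskip
\emph{Property (iv).}
We have $(A_i^{\pm1},\kappa\bd)=(I,\bd)^\kappa\,(U_i^{\pm1},\bzer)^r$ for all $\bd\in\Z^2$, and $\kappa$ divides $r$. \qed

\section{Finite index subgroups}\label{sec:finite}

This section proves Proposition~\ref{prop:finite}.
The group $\Gamma$ contains a normal subgroup of $\SL(3,\Z)$ of some finite index $\kappa$, so it contains all $\kappa$-th powers.
Take the graph and the set $\mF$ given by Proposition~\ref{prop:automaton} for this $\kappa$.
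Let $Q$ consist of the states of the graph and two new symbols $\circ$ and $*$.
We make three further choices, in this order: vectors $\bv_q,\varphi_q$ for $q\in Q$, the exponent $r$, and an integer $N$.
None of them depends on $x$.

\subsection{Transvections in general position}
\begin{lem}\label{lem:flags}
There exist integer column vectors $\bv_q$ and integer row vectors $\varphi_q$, $q\in Q$, with $\varphi_q\bv_q=0$ and the following property.
If $p,q\in Q$ and $C\in\mF\setminus\{0\}$, then $\varphi_pC\bv_q\ne0$, unless $p=q$ and $C$ is a scalar matrix.
\end{lem}
\begin{proof}
Regard the coordinates of vectors $\bv_q,\bw_q$, $q\in Q$, as variables, and consider the polynomials $\det(\bv_p,\bw_p,C\bv_q)$.
If $p\ne q$ and $C\ne0$, this polynomial is non-zero, since its three columns can be chosen independently.
If $p=q$ and $C$ is not scalar, it is also non-zero, since $\bv$ and $C\bv$ are linearly independent for some $\bv$.
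The product of these finitely many non-zero polynomials is non-zero at some integer point.
Choose such a point, and define $\varphi_q$ by $\varphi_q\bz=\det(\bv_q,\bw_q,\bz)$.
\end{proof}

Let $\eta>0$ be the least non-zero value of $|\varphi_pC\bv_q|$ for $p,q\in Q$ and $C\in\mF$.
Let $c\ge1$ bound all $\|\bv_q\|$ and $\|\varphi_q\|$, and let $\rho\geq 1$ bound the norms of the elements of $\mF$.
Fix a multiple $r$ of $\kappa$ that is large enough for Proposition~\ref{prop:automaton} and satisfies
\begin{equation}\label{eq:r}
\frac{\rho}{\lambda-1}<\min\Big\{1,\frac{\eta}{2c^2}\Big\}.
\end{equation}
This fixes $\mA$, the $E_x$, and $\mE$.
Call a triple $(p,E,q)\in Q\times\mE\times Q$ \emph{admissible} if $p\ne q$ or $E\ne I$.
The next lemma passes from the finite set $\mF$ to the infinite set $\mE$.

\begin{lem}\label{lem:transverse}
Put $\varepsilon\coloneqq\eta/(4\rho)$.
Every admissible triple $(p,E,q)$ satisfies $|\varphi_pE\bv_q|\ge\varepsilon\|E\|$.
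\end{lem}
\begin{proof}
Expand $E$ as in Proposition~\ref{prop:automaton}(iii), and let $d$ be the largest index with $C_d\ne0$.
By~\eqref{eq:lead} and~\eqref{eq:r}, we have $E=\lambda^d(C_d+R)$ with $\|R\|<\min\{1,\eta/(2c^2)\}$.

Suppose that $C_d$ is scalar.
Then its bottom right entry is non-zero, so $d=0$ and $C_d=I$.
Hence $E-I$ is an integer matrix of norm less than one, and $E=I$.
By admissibility, $p\ne q$.

So Lemma~\ref{lem:flags} gives $|\varphi_pC_d\bv_q|\ge\eta$ in every case.
Therefore
\[
|\varphi_pE\bv_q|\ge\lambda^d(\eta-c^2\|R\|)\ge\lambda^d\eta/2,
\]
while $\|E\|\le2\rho\lambda^d$.
\end{proof}

Put $\delta\coloneqq\min\{1,\varepsilon/(2c)\}$, and fix a multiple $N$ of $\kappa$ with $N\ge4c/(\varepsilon\delta)$.
Define
\[
T_q\coloneqq I+N\bv_q\varphi_q=(I+\bv_q\varphi_q)^N\in\Gamma\qquad(q\in Q).
\]

\begin{lem}\label{lem:pingpong}
Let $k\ge0$, let $(q_i,E_i,q_{i+1})$ be admissible for $0\le i\le k$, and let $Z_i\in\{T_{q_i},T_{q_i}^{-1}\}$ for $1\le i\le k$.
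Then
\[
\varphi_{q_0}\,E_0Z_1E_1\cdots Z_kE_k\,\bv_{q_{k+1}}\ne0.
\]
\end{lem}
\begin{proof}
For $q\in Q$, let $V_q\coloneqq\{t(\bv_q+\byy)\mid t\in\R\setminus\{0\},\ \|\byy\|\le\delta\}$.
Let $(p,E,q)$ be admissible and $\bz=t(\bv_q+\byy)\in V_q$.
By Lemma~\ref{lem:transverse},
\begin{equation}\label{eq:cone}
|\varphi_pE\bz|\ge|t|\,\|E\|\,(\varepsilon-c\delta)\ge\tfrac{\varepsilon}{2}\,|t|\,\|E\|>0.
\end{equation}
Also $\|E\bz\|\le2c\,|t|\,\|E\|$.
Putting $t'\coloneqq\pm N\varphi_pE\bz$, we obtain
\[
T_p^{\pm1}E\bz=t'\bv_p+E\bz,\qquad\frac{\|E\bz\|}{|t'|}\le\frac{4c}{N\varepsilon}\le\delta.
\]
Thus $T_p^{\pm1}E$ maps $V_q$ into $V_p$.
Applying this $k$ times shows that $Z_1E_1\cdots Z_kE_k\bv_{q_{k+1}}\in V_{q_1}$.
Now apply~\eqref{eq:cone} to $(q_0,E_0,q_1)$.
\end{proof}

\subsection{The generators}
Let $\mG_0$ consist of the matrices $T_p^{-1}ET_q$, one for each transition of $\mA$ from $p$ to $q$ with label $E$.
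Define
\[
J_+\coloneqq T_\tau^{-1}T_*T_\circ,\qquad
J_-\coloneqq T_\tau^{-1}T_*^{-1}T_\circ,\qquad
M_x\coloneqq T_\circ^{-1}E_xT_\iota,
\]
and put $\mG\coloneqq\mG_0\cup\{J_+,J_-\}$.
All these matrices lie in $\Gamma$ by Proposition~\ref{prop:automaton}(iv).

Consider a non-empty product of elements of $\mG\cup\{M_x\}$, with each generator written out as in its definition.
Whenever one generator ends with $T_q$ and the next begins with $T_q^{-1}$, delete these two factors.
Make no other cancellations.
What remains has the form
\begin{equation}\label{eq:normal}
Z_1E_1Z_2\cdots E_{k-1}Z_k,\qquad k\ge2,
\end{equation}
where the $Z_i=T_{q_i}^{\pm1}$ are the surviving transvection factors, and $E_i$ is the possibly empty product of the factors between $Z_i$ and $Z_{i+1}$.

\begin{lem}\label{lem:admissible}
If $x\notin\Halt$, then every triple $(q_i,E_i,q_{i+1})$ in~\eqref{eq:normal} is admissible.
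\end{lem}
\begin{proof}
Suppose first that $Z_i$ ends one generator and $Z_{i+1}$ begins the next.
Then $E_i=I\in\mE$, and $q_i\ne q_{i+1}$ because the pair was not deleted.

For the other case, extend $\mA$ by three transitions
\[
\tau\xrightarrow{\ I\ }*\xrightarrow{\ I\ }\circ\xrightarrow{\ E_x\ }\iota .
\]
Within each generator, two successive transvection factors and the matrix between them describe a transition of the extended automaton.
A deletion joins two consecutive transitions, and factors $T_*^{\pm1}$ are never deleted.
Hence $E_i=\ev(\pi)$ for a non-empty path $\pi$ from $q_i$ to $q_{i+1}$ that does not have $*$ as an interior vertex.
Such a path uses the label $E_x$ at most once, and only before any transition of $\mA$.
So $E_i\in\mE$.

It remains to show that $E_i\ne I$ when $q_i=q_{i+1}$.
If $q_i\ne*$, then $\pi$ is a closed path avoiding $*$.
It lies in $\mA$, and Proposition~\ref{prop:automaton}(ii) applies.
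If $q_i=*$, then $E_i=E_x\ev(\pi')$ for an accepting path $\pi'$ of $\mA$, and Proposition~\ref{prop:automaton}(i) applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
The set $\mG$ is fixed, and $M_x$ is computable from $x$.

Suppose $x\in\Halt$, and let $\pi$ be an accepting path with $E_x\ev(\pi)=I$.
Multiplying $M_x$ by the elements of $\mG_0$ along $\pi$ gives
\[
Y\coloneqq T_\circ^{-1}E_x\ev(\pi)T_\tau=T_\circ^{-1}T_\tau.
\]
Then $YJ_\pm=T_\circ^{-1}T_*^{\pm1}T_\circ$, so $I=YJ_+YJ_-\in\gen{\mG\cup\{M_x\}}$.

Suppose $x\notin\Halt$, and write an arbitrary $Y\in\gen{\mG\cup\{M_x\}}$ in the form~\eqref{eq:normal}.
Choose $p\in Q\setminus\{q_1,q_k\}$, so that $(p,I,q_1)$ and $(q_k,I,p)$ are admissible.
Lemmas~\ref{lem:admissible} and~\ref{lem:pingpong} give $\varphi_pY\bv_p\ne0$.
Since $\varphi_p\bv_p=0$, we conclude that $Y\ne I$.
\end{proof}

\section{Infinite index subgroups}\label{sec:infinite}

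This section proves Proposition~\ref{prop:infinite}.
It is independent of Sections~\ref{sec:sim} and~\ref{sec:finite} and does not share their notation.
Let $W$ be the plane spanned by $\be_1,\be_2$, and let $\mathsf P$ be its stabilizer in $\SL(3,\Z)$.
Then $\SA$ has index two in $\mathsf P$.
Multiplying each matrix by its bottom right entry gives an isomorphism $\mathsf P\to\GA$.

\begin{lem}\label{lem:intermediate}
If $\SA\le\Gamma\le\SL(3,\Z)$ and $\Gamma\not\le\mathsf P$, then $\Gamma$ has finite index.
\end{lem}
\begin{proof}
Take $g\in\Gamma$ with $gW\ne W$.
The group $\SA$ contains every transvection $I+\bv\varphi$ with $\bv\in W$.
By conjugation, $\Gamma$ also contains those with $\bv\in gW$.
Choose an integer vector $\bw\in gW\setminus W$.
Let $R$ be the matrix with columns $\be_1,\be_2,\bw$, and put $c\coloneqq\det R\neq0$.
Since $cR^{-1}$ is integral, for $i\ne j$ we have
\[
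R(I+c\,\be_i\be_j^\top)R^{-1}=I+(R\be_i)(c\,\be_j^\top R^{-1})\in\Gamma.
\]
By Theorem~\ref{thm:tits}, $\Gamma$ contains a finite index subgroup of $R\,\SL(3,\Z)R^{-1}$.
The group $R\,\SL(3,\Z)R^{-1}$ contains all elements of $\SL(3,\Z)$ congruent to $I$ modulo $c$, and the lemma follows.
\end{proof}

It therefore suffices to show that the Group Problem in $\GA$ is in NP.
Let the input be $g_i=(A_i,\ba_i)$, $1\le i\le K$, viewed as affine maps of $\R^2$.
Put $S\coloneqq\gen{g_1,\dots,g_K}$ and $G\coloneqq\gen{A_1,\dots,A_K}$.
If $S$ is a group, so is $G$.
By Theorem~\ref{thm:bhp}, we can verify in NP that $G$ is a group, by checking that $A_i^{-1}\in G$ for all $i$.
Call an element \emph{even} or \emph{odd} according as its determinant is $1$ or $-1$.
If all generators are even, Theorem~\ref{thm:dong} applies.

Assume from now on that $G$ is a group and that $g_1$ is odd.
We will decide in polynomial time whether $S$ is a group.
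Let $\Lambda\coloneqq\{\bv\mid(I,\bv)\in S\}$, which we identify with the set of translations in $S$.
Let $C$ be the closed convex cone generated by $\Lambda$.
The next lemma is a variant of the pumping argument in~\cite[Section~4]{Don25}.

\begin{lem}\label{lem:cone}
The cone $C$ is $G$-invariant. If $C$ is a linear subspace, then $S$ is a group.
\end{lem}
\begin{proof}
For $A\in G$, choose $(A,\ba),(A^{-1},\bb)\in S$.
If $\bv\in\Lambda$, then $(A,\ba)(I,\bv)^n(A^{-1},\bb)$ is the translation by $nA\bv+\ba+A\bb$.
Dividing by $n\to\infty$ gives $A\bv\in C$.

If $C$ is a subspace, the convex cone generated by $\Lambda$ is dense in $C$, hence equal to $C$.
So for non-zero $\bv\in\Lambda$, the vector $-\bv$ is a non-negative combination of elements of $\Lambda$.
As $\Lambda\subseteq\Z^2$, the coefficients can be taken rational.
Thus $-n\bv\in\Lambda$ for some $n\ge1$, and $-\bv=-n\bv+(n-1)\bv\in\Lambda$.
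So $\Lambda$ is a group.
Every $s\in S$ has some $s'\in S$ with $ss'\in\Lambda$, and then $s^{-1}=s'(ss')^{-1}\in S$.
\end{proof}

Let $G^+$ be the even subgroup of $G$.
It is generated by the matrices $A_i$ and $A_1A_iA_1^{-1}$ for even $A_i$, together with $A_iA_1^{-1}$ and $A_1A_i$ for odd $A_i$.

Suppose that $S$ is not a group.
Then $C$ is a ray, a half-plane, or a sector of angle less than $\pi$.
Since $G^+$ preserves orientation, it preserves each boundary ray of $C$, so it has a common eigenvector with positive eigenvalues.
If this direction is rational, the eigenvalues are all $1$.
If it is irrational and $G^+$ is non-trivial, the eigenline is defined over a real quadratic field, and its Galois conjugate is a second common eigenline.
Hence $G^+$ satisfies the hypothesis of one of the next two subsections.
Both hypotheses can be tested on the generators of $G^+$ in polynomial time, and if neither holds then $S$ is a group.

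\subsection{$G^+$ fixes a non-zero rational vector}
If $G^+$ is non-trivial, its fixed line is unique and therefore $G$-invariant.
If $G^+$ is trivial, then $G=\{I,A_1\}$.
Either way, we can compute a rational basis in which $G$ is upper triangular and one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $A_1=\diag(-1,1)$;
\item $A_1=\diag(1,-1)$, and $G^+$ is non-trivial.
\end{enumerate}
Call a real function \emph{one-signed} on a set if it is non-negative throughout or non-positive throughout, and is not identically zero.
If a homomorphism $\theta\colon S\to(\R,+)$ is one-signed on the generators, then $S$ is not a group.

\begin{lem}\label{lem:sign}
In cases (a) and (b), a homomorphism $\theta\colon S\to\R$ that is one-signed on $\Lambda$ is one-signed on the generators.
\end{lem}
\begin{proof}
Say $\theta\ge0$ on $\Lambda$.
Odd elements of $G$ have eigenvalues $1$ and $-1$.
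So for odd $s\in S$ we have $s^2\in\Lambda$, and $\theta(s)\ge0$.
For even $s$, this gives $n\theta(s)+\theta(g_1)=\theta(s^ng_1)\ge0$ for all $n\geq1$, so again $\theta(s)\ge0$.
As $\theta\ne0$, it is positive on some generator.
\end{proof}

\begin{lem}\label{lem:a}
In case (a), let $\theta(g)$ be the second coordinate of the translation part of $g$.
Then $S$ is not a group if and only if $\theta$ is one-signed on the generators.
\end{lem}
\begin{proof}
Every matrix in $G$ has bottom row $(0,1)$, so $\theta$ is a homomorphism. This gives the ``if'' direction.

Suppose that $S$ is not a group, so that $C$ is not a subspace.
The cone $C$ is invariant under $(x,y)\mapsto(-x,y)$, so it is not contained in the $x$-axis.
If $y$ took both signs on $C$, then $C$ would contain the $y$-axis, and would equal this axis or $\R^2$.
So $\theta$ is one-signed on $\Lambda$, and Lemma~\ref{lem:sign} applies.
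\end{proof}

In case (b), move the origin so that $g_1$ preserves the $x$-axis. This does not change $\Lambda$.
Each $g\in S$ now has the form
\[
g(x,y)=(x+\sigma ky+a,\ \sigma y+b),\qquad\sigma=\pm1,\quad k,a,b\in\Q.
\]
Put $\nu(g)\coloneqq(k,b)$ and $\theta(g)\coloneqq a-kb/2$. Note that $\nu(g_1)=(0,0)$.

\begin{lem}\label{lem:b}
In case (b), $S$ is not a group if and only if the vectors $\nu(g_i)$ lie on a line through the origin and $\theta$ is one-signed on the generators.
\end{lem}
\begin{proof}
Composing $g$ with a map $g'$ that has parameters $\sigma',k',a',b'$ gives
\[
\nu(gg')=\nu(g)+\sigma\nu(g'),\qquad\theta(gg')=\theta(g)+\theta(g')+\tfrac{\sigma}{2}(kb'-k'b).
\]
If the $\nu(g_i)$ lie on a line through the origin, then so does $\nu(S)$, and $\theta$ is a homomorphism.
This gives the ``if'' direction.

Suppose that $S$ is not a group.
If $C$ had a point with $y\ne0$, it would have points with both signs of $y$, by applying $A_1$.
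It would also contain the $x$-axis, by applying large positive and negative powers of a non-trivial element of $G^+$.
Then $C=\R^2$, which is excluded.
So $C$ is one half of the $x$-axis.
In particular, $b=0$ on $\Lambda$, and $\theta$ is one-signed on $\Lambda$.

On the even elements of $S$, the map $\nu$ is additive, $k$ takes both signs, and $k=0$ implies $b=0$.
If two even elements have $k>0>k'$, choose integers $n,n'\geq1$ with $nk+n'k'=0$.
Then $nb+n'b'=0$, so $b/k=b'/k'$.
Hence the values of $\nu$ on even elements lie on one line through the origin.
This line also contains $\nu(g)=\nu(gg_1)$ for odd $g$.
So $\theta$ is a homomorphism, and Lemma~\ref{lem:sign} applies.
\end{proof}

\subsection{$G^+$ is non-trivial and diagonalizable with positive eigenvalues}
Use a basis of common eigenvectors, defined over a real quadratic field.
The group $G^+$ is a discrete subgroup of $\{\diag(t,t^{-1})\mid t>0\}$, so it is infinite cyclic.
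The group $G$ permutes the two axes.
After swapping or negating basis vectors, either all odd elements of $G$ have the form $\diag(t,-t^{-1})$ with $t>0$, or they all have the form $\left(\begin{smallmatrix}0&t\\t^{-1}&0\end{smallmatrix}\right)$ with $t>0$.
Put $J\coloneqq\{1\}$ in the first case and $J\coloneqq\{1,2\}$ in the second.
Then the cone
\[
\Omega\coloneqq\{(x_1,x_2)\mid x_j\ge0\text{ for all }j\in J\}
\]
is $G$-invariant.

\begin{lem}\label{lem:c}
The semigroup $S$ is not a group if and only if there is a set of the form $\bz+\Omega$ or $\bz-\Omega$ that every generator maps into itself, and that some generator does not map onto itself.
\end{lem}
\begin{proof}
The ``if'' direction is clear. Suppose that $S$ is not a group.
The axes contain no non-zero lattice vector, so by $G^+$-invariance $C$ is a union of closed quadrants.
Being convex, $A_1$-invariant and not a subspace, it equals $\pm\Omega$.
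Negating the basis if necessary, assume $C=\Omega$.

For even $s\in S$, let $\chi_j(s)$ be the $j$-th diagonal entry of its linear part.
If $\chi_j(s)\ne1$, let $p_j(s)$ be the $j$-th coordinate of the unique fixed point of $s$.
Define
\[
z_j\coloneqq\inf\{p_j(s)\mid s\in S\text{ even},\ \chi_j(s)<1\}\quad(j\in J),\qquad z_j\coloneqq0\quad(j\notin J).
\]
To see that the infimum is finite, fix an even $s'\in S$ with $\chi_j(s')>1$.
For $s$ as in the infimum, there are $n,n'\ge1$ such that $s^n(s')^{n'}$ is a translation.
Its $j$-th coordinate is $(1-\chi_j(s)^n)(p_j(s)-p_j(s'))$, which is non-negative because $C=\Omega$.
So $p_j(s)\ge p_j(s')$.

Let $g\in S$ and $i\in J$.
The $i$-th coordinate of $g(x_1,x_2)$ is $\psi(x_j)$ for some $j\in J$ and some increasing affine function $\psi$.
Choose $g'\in S$ whose linear part is inverse to that of $g$.
For even $s$ with $\chi_j(s)<1$, the element $gs^ng'$ is even and satisfies
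\[
\chi_i(gs^ng')=\chi_j(s)^n<1,\qquad\lim_{n\to\infty}p_i(gs^ng')=\psi(p_j(s)).
\]
So $\psi(p_j(s))\ge z_i$, and taking the infimum gives $\psi(z_j)\ge z_i$.
Thus $g$ maps $\bz+\Omega$ into itself, where $\bz=(z_1,z_2)$.
If every generator mapped this set onto itself, we would have $\Lambda\subseteq\Omega\cap-\Omega$, contradicting $C=\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:infinite}]
By the reductions above, it remains to check the criteria of Lemmas~\ref{lem:a}--\ref{lem:c} in polynomial time.
For the first two this is immediate.
For the third, fix a sign.
The criterion asks for a point $\bz$ such that the numbers $\pm(g_i(\bz)-\bz)_j$, $1\le i\le K$, $j\in J$, are non-negative and have positive sum.
This is a system of linear inequalities in two unknowns over a real quadratic field.
Two rounds of Fourier--Motzkin elimination decide it in polynomial time.
\end{proof}

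\section{Extensions and obstacles to Group Membership}

We return to the notation of Sections~\ref{sec:sim} and~\ref{sec:finite}.
When the target need not be $I$, the automaton does not have to be closed into a cycle, and its states can be encoded within $\SA$.

\begin{thm}\label{thm:membership}
There is a finitely generated sub-semigroup of $\SA$ in which membership is undecidable.
\end{thm}
\begin{proof}
Take $\kappa=1$, and assign distinct indices $i(q)\ge3$ to the states $q$ of $\mA$.
By Lemma~\ref{lem:free}, we can choose $r$ so that Proposition~\ref{prop:automaton} holds and $A_0,A_1,A_2$ and all $A_{i(q)}$ are free generators.
Put $H_q\coloneqq(A_{i(q)},\bzer)$.
Let $S$ be the semigroup generated by the elements $H_p^{-1}EH_q$, one for each transition from $p$ to $q$ with label $E$.
We claim that
\[
H_\iota^{-1}E_x^{-1}H_\tau\in S\iff x\in\Halt.
\]
If $x\in\Halt$, multiply the generators along the path given by Proposition~\ref{prop:automaton}(i).

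Conversely, suppose that the target is a product of generators.
Cutting the corresponding sequence of transitions into maximal paths gives
\[
H_\iota^{-1}E_x^{-1}H_\tau=\prod_{j=1}^kH_{p_j}^{-1}\ev(\pi_j)H_{q_j},
\]
where $\pi_j$ is a non-empty path from $p_j$ to $q_j$, and $q_j\ne p_{j+1}$.
Pass to linear parts, writing those of $E_x^{-1}$ and $\ev(\pi_j)$ as reduced words in $A_0,A_1,A_2$.
By Proposition~\ref{prop:automaton}(ii), the word for $\pi_j$ is non-empty if $p_j=q_j$.
So both sides are reduced words.
Comparing the letters $A_{i(q)}^{\pm1}$ gives $k=1$, $p_1=\iota$ and $q_1=\tau$.
Thus $\pi_1$ is accepting and $\ev(\pi_1)=E_x^{-1}$, so $x\in\Halt$.
\end{proof}

The construction also applies to the \emph{vector} and \emph{scalar reachability} problems in $\SL(3,\Z)$.

\begin{cor}
There exist a finite set $\mG_0\subseteq\SL(3,\Z)$ and a vector $\byy\in\Z^3$ for which both of the following are undecidable:
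\begin{enumerate}[label=(\roman*)]
\item given $\byy'\in\Z^3$, whether $Y\byy=\byy'$ for some $Y\in\gen{\mG_0}$;
\item given an integer row vector $\psi$, whether $\psi Y\byy=0$ for some $Y\in\gen{\mG_0}$.
\end{enumerate}
\end{cor}
\begin{proof}
Take $\mG_0$ from Section~\ref{sec:finite}, and put
\[
\byy\coloneqq T_\tau^{-1}\bv_*,\qquad\byy'\coloneqq T_\iota^{-1}E_x^{-1}\bv_*,\qquad\psi\coloneqq\varphi_*E_xT_\iota.
\]
Then $\psi\byy'=0$.
If $x\in\Halt$, the matrix $T_\iota^{-1}E_x^{-1}T_\tau$ lies in $\gen{\mG_0}$ and solves both problems.
If $x\notin\Halt$ and $Y\in\gen{\mG_0}$, apply Lemma~\ref{lem:admissible} to the product $J_+M_xYJ_+$.
The part between its two factors $T_*$ equals $E_xT_\iota YT_\tau^{-1}$.
Lemma~\ref{lem:pingpong}, with $q_0=q_{k+1}=*$, gives $\psi Y\byy\ne0$.
So neither problem has a solution.
\end{proof}

Our method does not settle Group Membership in $\SL(3,\Z)$.
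If inverses are allowed, the loops at $s_5$ generate a group containing a lattice of translations of rank two.
For integer vectors with $\varphi\bv=0$, the map $E\mapsto\varphi E\bv$ is a homomorphism from this lattice to $\Z$.
It therefore vanishes at some $E\ne I$, and Lemma~\ref{lem:transverse} fails for every choice of the vectors $\bv_q,\varphi_q$.

Theorem~\ref{thm:membership} also relies on linear parts that generate a non-abelian free group.
It says nothing about Semigroup Membership in the solvable groups $\Z[\lambda]\rtimes_\lambda\Z$ singled out in~\cite[Section~6]{Don25}.
Finally, we have not tried to minimize the number of generators.
Eight suffice for the Identity Problem in $\SL(4,\Z)$~\cite{KNP18}, and it would be interesting to know how few suffice in $\SL(3,\Z)$.

\begin{thebibliography}{QSDL26}

\bibitem[BB74]{BB74} B.~S. Baker and R.~V. Book. Reversal-bounded multipushdown machines. \emph{J. Comput. System Sci.}, 8:315--332, 1974.

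\bibitem[BD24]{BD24} C.~Bodart and R.~Dong. The Identity Problem in virtually solvable matrix groups over algebraic numbers. arXiv:2404.02264, 2024.

\bibitem[BHP17]{BHP17} P.~C. Bell, M.~Hirvensalo and I.~Potapov. The identity problem for matrix semigroups in $\mathrm{SL}_2(\Z)$ is NP-complete. In \emph{Proc. SODA}, 2017.

\bibitem[BHP24]{BHP24} P.~C. Bell, M.~Hirvensalo and I.~Potapov. The membership problem for subsemigroups of $\mathrm{GL}_2(\Z)$ is NP-complete. \emph{Inform. and Comput.}, 296:105132, 2024.

\bibitem[BP10]{BP10} P.~C. Bell and I.~Potapov. On the undecidability of the identity correspondence problem and its applications for word and matrix semigroups. \emph{Internat. J. Found. Comput. Sci.}, 21:963--978, 2010.

\bibitem[CCZ20]{CCZ20} M.~Cadilhac, D.~Chistikov and G.~Zetzsche. Rational subsets of Baumslag-Solitar groups. In \emph{Proc. ICALP}, 2020.

\bibitem[CK05]{CK05} C.~Choffrut and J.~Karhum\"aki. Some decision problems on integer matrices. \emph{RAIRO Theor. Inform. Appl.}, 39:125--131, 2005.

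\bibitem[Del17]{Del17} J.~Delgado. \emph{Extensions of free groups: algebraic, geometric, and algorithmic aspects}. PhD thesis, Universitat Polit\`ecnica de Catalunya, 2017.

\bibitem[dlH00]{dlH00} P.~de la Harpe. \emph{Topics in Geometric Group Theory}. University of Chicago Press, 2000.

\bibitem[Don25]{Don25} R.~Dong. The Identity Problem in the special affine group of $\Z^2$. \emph{Log. Methods Comput. Sci.}, 21(2), article 21, 2025. First version: arXiv:2301.09502, 2023.

\bibitem[GM16]{GM16} T.~Gelander and C.~Meiri. Maximal subgroups of $\mathrm{SL}(n,\Z)$. \emph{Transform. Groups}, 21, 2016.

\bibitem[HN24]{HN24} V.~Halava and R.~Niskanen. On simulating Turing machines with matrix semigroups with integrality tests. \emph{Theoret. Comput. Sci.}, 1005:114637, 2024.

\bibitem[KNP18]{KNP18} S.-K. Ko, R.~Niskanen and I.~Potapov. On the identity problem for the special linear group and the Heisenberg group. In \emph{Proc. ICALP}, 2018.

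\bibitem[Loh21]{Loh21} M.~Lohrey. Subgroup membership in $\mathrm{GL}(2,\Z)$. In \emph{Proc. STACS}, 2021.

\bibitem[LS10]{LS10} M.~Lohrey and B.~Steinberg. Submonoids and rational subsets of groups with infinitely many ends. \emph{J. Algebra}, 324, 2010.

\bibitem[Mar47]{Mar47} A.~Markov. On certain insoluble problems concerning matrices. \emph{Dokl. Akad. Nauk SSSR}, 57:539--542, 1947.

\bibitem[Mik66]{Mik66} K.~A. Mikhailova. The occurrence problem for direct products of groups. \emph{Mat. Sb.}, 70(112):241--251, 1966.

\bibitem[Pat70]{Pat70} M.~S. Paterson. Unsolvability in $3\times3$ matrices. \emph{Stud. Appl. Math.}, 49:105--107, 1970.

\bibitem[QSDL26]{QSDL26} T.~Quartz, I.~O. Shevchenko, H.~De Sterck and J.~Liu. Mortality is undecidable for $2\times2$ integer matrices. arXiv:2611.06562, 2026.

\bibitem[Tit72]{Tit72} J.~Tits. Free subgroups in linear groups. \emph{J. Algebra}, 20:250--270, 1972.

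\bibitem[Tit76]{Tit76} J.~Tits. Syst\`emes g\'en\'erateurs de groupes de congruence. \emph{C. R. Acad. Sci. Paris S\'er. A}, 283:693--695, 1976.

\end{thebibliography}

\end{document}
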